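\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm, mathrsfs, enumitem, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{dfn-plain}{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{thm}
\setlist[enumerate]{label=(\roman*), leftmargin=*, itemsep=.5ex}
\setlist[itemize]{label=$\circ$, leftmargin=*, itemsep=.5ex}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\fK}{\mathsf K}
\newcommand{\fL}{\mathsf L}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
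\newcommand{\sO}{\mathscr O}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sT}{\mathscr T}
\newcommand{\frp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\bmu}{\overline\mu}
\newcommand{\mumax}{\mu^{\max}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\gr}{gr}

\title[Generic semipositivity in large characteristic]{Generic semipositivity of differential forms \\ in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the generic semipositivity theorem of Miyaoka and Campana--P\u aun in characteristic $p$, up to an arbitrarily small multiple of the canonical class. The lower bound on $p$ depends only on the dimension and on that multiple, and neither the bound nor the error term can be removed. In particular, the tangent sheaf of every Calabi--Yau variety of dimension $n$ in characteristic $p \ge p_0(n)$ is strongly semistable for all polarizations, and Bogomolov--Sommese vanishing holds on it. The varieties need not be liftable or Frobenius split, and they may be unirational.
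\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of what is known about differential forms on complex projective varieties rests on one principle: unless the variety is covered by rational curves, its cotangent sheaf has no negative part. To discuss this principle over other fields, we use the following terms. (Our conventions are collected in Section~\ref{sec notation}.)

\begin{dfn-plain}[Generic semipositivity]
Let $X$ be a normal $\Q$-factorial projective variety over an algebraically closed field, and let $\eta \ge 0$.
\begin{itemize}
\item The sheaf $\Omega^1_X$ is \emph{generically semipositive up to $\eta K_X$} if for all $m \ge 1$ and all torsion-free quotients $\sQ$ of $(\Omega_X^1)^{\otimes m}$, the class
\[ c_1(\sQ) + \eta \, m \rk(\sQ) \, K_X \]
is pseudo-effective.
\item The variety $X$ is \emph{separably uniruled} if there is a generically \'etale dominant rational map $V \times \PP^1 \dashrightarrow X$.
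\end{itemize}
\end{dfn-plain}

For a complex projective manifold with $K_X$ pseudo-effective, one can take $\eta = 0$. This is a theorem of Campana and P\u aun~\cite{CP19}, extending work of Miyaoka~\cite{Miy87}. If $K_X \equiv 0$, it says that the tangent bundle is semistable, which also follows from Yau's theorem~\cite{Yau78}.

Such results limit the positivity of subsheaves of $\Omega^i_X$, and this links them to the extension problem for differential forms~\cite{GKKP11}. Graf~\cite{Gra21} proved the Logarithmic Extension Theorem for log canonical surfaces in characteristic $p \ge 7$. He traced its failure in higher dimensions to the failure of Bogomolov--Sommese vanishing: in dimension $n \ge p - 2$, there are Calabi--Yau varieties whose sheaf of $(n-1)$-forms contains an ample line bundle.

We show that phenomena of this kind disappear as soon as $p$ is large compared to the dimension alone. Two things stand in the way of such a statement.
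\begin{itemize}
\item The varieties in question do not form a bounded family, so the result cannot be spread out from characteristic zero. Even in a bounded family, new polarizations and new subsheaves may appear modulo $p$.
\item Miyaoka's method turns a negative quotient of $\Omega^1_X$ into a covering family of rational curves. In characteristic $p$ this is no contradiction, since there are unirational K3 surfaces for arbitrarily large $p$.
\end{itemize}
Our main result is the following.

\begin{thm}[Generic semipositivity] \label{main}
For every $n \ge 1$ and $\eta > 0$ there is a number $p_0(n, \eta)$ with the following property. Let $X$ be a normal $\Q$-factorial projective variety of dimension $n$ over an algebraically closed field of characteristic $p \ge p_0(n, \eta)$. Assume that $X$ has canonical singularities and $K_X$ is pseudo-effective or, more generally, that $X$ is not separably uniruled. Then $\Omega^1_X$ is generically semipositive up to $\eta K_X$.
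\end{thm}

For Calabi--Yau varieties the error term vanishes, and we get our second main result.

\begin{thm}[Calabi--Yau varieties] \label{main CY}
For every $n \ge 2$ there is a number $p_0(n)$ such that the following holds for every $n$-dimensional $\Q$-factorial projective variety $X$ with canonical singularities and $K_X \equiv 0$ over an algebraically closed field of characteristic $p \ge p_0(n)$. Let $\sE$ be the reflexive hull of $(\Omega^1_X)^{\otimes a} \otimes \sT_X^{\otimes b}$, for any $a, b \ge 0$.
\begin{enumerate}
\item The tangent sheaf $\sT_X$ is strongly semistable for every polarization.
\item If $\sL \subset \sE$ has rank one, then $-c_1(\sL)$ is pseudo-effective. In particular, every Weil divisorial subsheaf of $\Omega_X^{[i]}$ has Kodaira dimension at most zero.
\item Linearly independent global sections of $\sE$ are independent at every point outside a set of codimension two. In particular, $h^0(X, \Omega_X^{[i]}) \le \binom ni$.
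\item If $X$ is smooth, then $c_2(X) \cdot H^{n-2} \ge 0$ for every ample $H$, and the Albanese map of $X$ is surjective and separable.
\end{enumerate}
\end{thm}

\subsection*{Further results in this paper}

For smooth varieties of arbitrary Kodaira dimension, we find that several well-known pathologies are confined to varieties of general type.

\begin{cor}[Vanishing and extension] \label{cor van}
Let $X$ be a smooth projective variety of dimension $n \ge 2$ in characteristic $p \ge p_0(n)$. If $K_X$ is not big, then no tensor power of $\Omega_X^1$ contains a big line bundle. In that case, for every ample line bundle $L$:
\begin{enumerate}
\item $H^0(X, \Omega_X^i \otimes L^{-1}) = 0$ for all $i$, and $H^1(X, L^{-1}) = 0$.
\item The affine cone over $(X, L)$ satisfies the Logarithmic Extension Theorem. That is, reflexive forms on it have at most logarithmic poles on any normal proper birational model.
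\end{enumerate}
\end{cor}

\begin{cor}[Second Chern class] \label{cor c2}
Given $n \ge 2$ and $\eta > 0$, the following holds for all sufficiently large $p$. If $X$ is a smooth projective $n$-fold in characteristic $p$ with $K_X$ nef, then $(c_2(X) + \eta K_X^2) \cdot H^{n-2} \ge 0$ for every ample $H$.
\end{cor}

On the way, we prove an analog of Birkar's effective birationality theorem for polarized varieties~\cite{Bir23}. It is essential for our application that $M$ need not be nef.

\begin{thm}[Effective birationality] \label{birat}
For every $n$ there are numbers $m_0$ and $p_1$ with the following property. Let $X$ be a normal $\Q$-factorial projective $n$-fold in characteristic $p \ge p_1$ which is not separably uniruled. If $M$ is a Weil divisor such that $M$ and $M - K_X$ are big, then $|mM|$ defines a birational map for some $m \le m_0$.
\end{thm}

\subsection*{Sharpness of results}

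Theorem~\ref{main} is false for $\eta = 0$ in every positive characteristic, already for surfaces, and $p_0(n)$ must tend to infinity with $n$. See Section~\ref{sharp}. We do not obtain a numerical value for $p_0$, because the constants in Lemma~\ref{resolution} come from Noetherian induction. We also do not treat boundary divisors.

\subsection*{Relation to earlier work}

Langer~\cite{Lan15} proved strong semistability of $\sT_X$ for smooth $X$ with $K_X \equiv 0$ under a mild bound on $p$, provided that $X$ is not uniruled at all. Jovinelly, Lehmann and Riedl~\cite[Thm.~3.6]{JLR26} recently showed that on a globally $F$-split variety, every quotient of $\sT_X$ has pseudo-effective determinant. This settles the $F$-split case of Theorem~\ref{main CY}(i) in all characteristics. Both hypotheses exclude the unirational K3 surfaces.

For surface pairs not of log general type, Bogomolov--Sommese vanishing in large characteristic is due to Kawakami~\cite{Kaw22}. Vanishing of $H^1(X, L^{-1})$ on threefolds is studied in~\cite{KT26}, and extension theorems for $F$-singularities in~\cite{Kaw26}.

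\subsection*{Outline of proof}

We use neither the Minimal Model Program nor a resolution of~$X$. The argument has three steps.

\subsubsection*{Step 1: An approximate statement}

Let $|N|$ be birational, with $N - K_X$ big. We show in Section~\ref{sec foliation} that a subsheaf of $\sT_X$ has slope at most $\eps \, N \cdot \alpha$ if $p$ is large in terms of $n$ and $\eps$. Otherwise a slope inequality in the style of Bost~\cite{Bos01} and Bogomolov--McQuillan~\cite{BM16} produces a foliation with algebraic leaves \emph{of bounded degree}. These leaves do form a bounded family, so they have smooth models. Then a positivity theorem for direct images gives a contradiction.

\subsubsection*{Step 2: Effective birationality}

To use Step~1, we need birational systems of small degree. These come from Theorem~\ref{birat}, which is proved in Sections~\ref{sec minima} and~\ref{sec birat}. Here the fibres of bounded degree arise from a gap between successive Seshadri minima, as in~\cite{EKL95, HK03, AI20}. The idea of first proving birational boundedness and then bounding $m$ is familiar from~\cite{HMX13, Bir23}.

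\subsubsection*{Step 3: Removing the polarization}

By convexity, it suffices to consider classes $\alpha$ that are normal to the pseudo-effective cone at a smooth boundary point. For such $\alpha$, every divisor of positive degree can be made big while changing its degree as little as we like. We apply this to the determinant of the destabilizing subsheaf itself. Steps~1 and~2 then bound its slope by a small fraction of that same slope, plus a small multiple of $K_X \cdot \alpha$.

\section{Notation and conventions} \label{sec notation}

\subsection*{Varieties and divisors}

The ground field $k$ is algebraically closed of characteristic $p > 0$, and $q = p^e$ always denotes a power of $p$. Throughout, $X$ is a normal $\Q$-factorial projective variety of dimension $n$ with function field $\fK$. A \emph{divisor} is a Weil divisor with integer coefficients, and we regard $H^0(X, D)$ as a subspace of $\fK$. For additive subgroups $V, W \subset \fK$, we write $VW$ for the group spanned by all products, and $W^a$ for the $a$-fold product. The field of $q$-th powers of a field $\fL$ is written $\fL^{(q)}$. Unadorned tensor products of fields and vector spaces are over $k$.

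If $X$ is canonical and separably uniruled, the ramification formula gives a covering family of $K_X$-negative curves. So the second hypothesis in Theorem~\ref{main} is indeed more general than the first.

\subsection*{Slopes}

A \emph{movable class} is a nonzero linear form $\alpha$ on $N^1(X)_\R$ that is non-negative on the pseudo-effective cone. Sheaves on $X$ are torsion-free and are only considered outside of closed sets of codimension two. We write $\mu_\alpha$ for the slope and $\mumax_\alpha$ for the maximal slope of a subsheaf. For Harder--Narasimhan filtrations in this generality, see~\cite{GKP16} and~\cite[Sec.~2]{JLR26}. With $\mathrm{Fr}$ the Frobenius map, put
\[ \bmu_\alpha(\sE) = \sup_{e \ge 0} \; p^{-e} \mumax_\alpha(\mathrm{Fr}^{e*} \sE). \]

\subsection*{Generic fibres}

A \emph{base field} is an intermediate field $k \subset \fL \subset \fK$ such that $\fK/\fL$ is a regular extension. Its transcendence degree $\operatorname{trdeg}(\fK/\fL)$ is denoted by $d$. A \emph{model} is a normal projective variety $Y$ over $\fL$ with function field $\fK$.

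Suppose that $H \subset H^0(X, N)$ is a subspace whose ratios generate $\fK$ over $\fL$. It defines a geometrically integral variety
\[ F = \Proj \textstyle\bigoplus_j \fL H^j \]
in a projective space over $\fL$, which we call the \emph{fibre}. If a model $Y$ dominates $F$, then $H_Y$ denotes the pullback of a hyperplane.

\subsection*{The trace map}

Fix $0 \ne \omega \in \Omega^n_{\fK/k}$, and let $K_X$ and $K_Y$ be its divisors on $X$ and on a model $Y$. The iterated Cartier operator, written as $w \omega \mapsto \Tr_q(w) \omega$, gives a surjective additive map $\Tr_q \colon \fK \to \fK$ with $\Tr_q(f^q w) = f \Tr_q(w)$. It maps $\sO_X(K_X + qD)$ into $\sO_X(K_X + D)$, and likewise on $Y$.

\subsection*{Implicit functions}

We will need the following estimate twice.

\begin{lem} \label{hensel}
Let $A$ be a domain and let $\phi_1, \dots, \phi_c \in A[[T_1, \dots, T_s, u_1, \dots, u_c]]$ have no constant term. If $J = \det(\partial \phi/\partial u)(0) \ne 0$, then the solution $u(T)$ of $\phi = 0$ with $u(0) = 0$ has its components in $A[[T/J^2]]$.
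\end{lem}

\begin{proof}
Substitute $T = J^2 T'$ and $u = J u'$, and multiply $\phi$ by $J^{-2}$ times the adjugate of $(\partial \phi/\partial u)(0)$. The new system has coefficients in $A$, and its Jacobian matrix with respect to $u'$ at the origin is the identity.
\end{proof}

\section{Slopes and Frobenius}

The next two lemmas are due to Ramanan--Ramanathan~\cite{RR84} and Langer~\cite{Lan04}, for the usual polarizations. We recall the arguments, since we need them for an arbitrary movable class $\alpha$, which we drop from the notation.

\begin{lem}[Tensor products] \label{tensor}
We have $\bmu(\sE_1 \otimes \sE_2) \le \bmu(\sE_1) + \bmu(\sE_2)$ and $\bmu(\Sym^l \sE) \le l \, \bmu(\sE)$.
\end{lem}

\begin{proof}
Let $E_i$ be the generic fibre of $\sE_i$ over the perfect closure of $\fK$. A subspace of $E_i$ corresponds to a saturated subsheaf of some $\mathrm{Fr}^{e*} \sE_i$, and we give it the degree $p^{-e} c_1 \cdot \alpha$. Passing to exterior powers, it suffices to prove the following. If $\rho$ is a polynomial representation of $\prod \mathrm{GL}(E_i)$, homogeneous of degree $l_i$ in the $i$-th factor, then every line $\ell \subset \rho$ has degree at most $\sum l_i \bmu(\sE_i)$.

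If $\ell$ is unstable for $\prod \mathrm{SL}(E_i)$, let $0 \subset E_{i,1} \subset E_{i,2} \subset \cdots$ be its instability flags, which are defined over the perfect closure~\cite{Kem78}. Otherwise take the trivial flags. By~\cite[Prop.~1.12]{RR84}, the leading term of $\ell$ is not a zero of some homogeneous polynomial of degree $a > 0$ which is semi-invariant for the Levi subgroup, with character
\[ \textstyle\prod_{i,j} \det(E_{i,j}/E_{i,j-1})^{c_{i,j}}, \qquad c_{i,1} \ge c_{i,2} \ge \cdots. \]
As $\rho$ is polynomial, $c_{i,j} \ge 0$ and $\sum_j c_{i,j} \dim(E_{i,j}/E_{i,j-1}) = a l_i$. The polynomial gives a nonzero map from $\ell^{\otimes a}$ to the above product of determinants, regular in codimension one. Taking degrees and summing by parts, we get $a \deg \ell \le \sum a l_i \bmu(\sE_i)$.
\end{proof}

\begin{lem}[Frobenius instability] \label{instab}
Assume $p \ge 4n$ and put $\nu = \max\{0, \mumax(\Omega_X^1)\}$. If $\rk \sE \le n$, then $\bmu(\sE) \le \mumax(\sE) + 2n\nu/p$.
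\end{lem}

\begin{proof}
Put $\delta = 2n\nu/p$ and argue by induction on the rank. We may assume that $\sE$ is semistable but not strongly so. After replacing it by a Frobenius pullback, $\mathrm{Fr}^* \sE$ is unstable. By Cartier descent, a proper step $\sG$ of its Harder--Narasimhan filtration is not preserved by the canonical connection. This gives a nonzero map $\sT_X \to \sG^\vee \otimes (\mathrm{Fr}^* \sE/\sG)$. By Lemma~\ref{tensor} and induction, the two slopes adjacent to $\sG$ differ by at most $\nu + 2\delta$. Hence
\[ p \big( \bmu(\sE) - \mu(\sE) \big) \le (n-1)(\nu + 2\delta) + \delta \le n\nu + 2n\delta \le p \delta. \qedhere \]
\end{proof}

Note that a saturated subsheaf of $\Omega_X^1$ has degree $K_X \cdot \alpha$ plus the degree of its annihilator in $\sT_X$. Therefore
\begin{equation} \label{nu}
\nu \le \max\{0, K_X \cdot \alpha\} + n \max\{0, \mumax(\sT_X)\}.
\end{equation}

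\section{Fibres of bounded degree}

The following lemma is the only place where results from characteristic zero enter.

\begin{lem}[Smooth models] \label{resolution}
Given $n$ and $b$, there is a number $b'$ with the following property. Let $\fL$ be a field of characteristic $p > b'$, and $F \subset \PP_\fL$ a geometrically integral variety of dimension $1 \le d \le n$ and degree at most $b$. Let $\Sigma \not\supset F$ be a hypersurface of degree at most $b$. Then there are a birational morphism $Y \to F$ with $Y$ smooth and projective over $\fL$, a very ample divisor $A$ and an snc divisor $G + G_0$ on $Y$ such that:
\begin{enumerate}
\item $G$ contains the exceptional locus and the preimage of $\Sigma$, while $G_0$ is the pullback of a hyperplane.
\item $A^d \le b'$ and $(G + G_0) \cdot A^{d-1} \le b'$.
\item Either $K_Y$ is pseudo-effective, or there is a generically \'etale dominant map $V \times \PP^1 \dashrightarrow Y$ over $\fL$.
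\end{enumerate}
\end{lem}

\begin{proof}
After passing to the linear span of $F$, the pairs $(F, \Sigma)$ are parametrized by a scheme $\mathcal H$ of finite type over $\Z$. Consider a point $h \in \mathcal H$ of characteristic zero. Over its residue field, the theorems of Hironaka and Bertini give $Y$, $A$, $G$ and $G_0$, and the dichotomy~(iii) holds by~\cite{BDPP13}. These data spread out over a dense open subset of the closure of $h$. Pseudo-effectivity of $K_Y$ passes to all fibres over that subset, by semicontinuity of $h^0$. By Noetherian induction, finitely many such subsets cover $\mathcal H_\Q$. The complement of their union is constructible and has no points of characteristic zero, so it lies over finitely many primes.
\end{proof}

In particular, if $F$ is a fibre of $X$ and $X$ is not separably uniruled, then $K_Y$ is pseudo-effective.

\begin{lem}[Integral classes are not small] \label{gamma}
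There is a rational number $\gamma = \gamma(n, b) > 0$ such that the following holds in the situation of Lemma~\ref{resolution}. Let $\Delta$ be an effective $\Q$-divisor with $G_0 \subset \operatorname{supp} \Delta \subset G + G_0$ which is numerically equivalent to an integral divisor. Then $\Delta - \gamma G_0$ is pseudo-effective.
\end{lem}

\begin{proof}
Let $E_1, \dots, E_s$ be the components of $G + G_0$, so $s \le b'$. General linear projections show that each $b'A - E_i$ is nef. Hence the integers $E_i \cdot E_j \cdot A^{d-2}$ are bounded in terms of $b'$. Consider the polytope of all $x \in \R_{\ge 0}^s$ with $\sum x_i E_i \equiv \Delta$. By the Hodge index theorem, this equivalence can be tested by intersecting with $A^{d-1}$ and, if $d \ge 2$, with the classes $E_j \cdot A^{d-2}$. We get linear equations with bounded integer coefficients and integer right-hand sides. By Cramer's rule, the nonzero coordinates of any vertex are at least $1/C$, where $C$ depends only on $b'$. For each $E_i \subset G_0$, some vertex has $x_i > 0$. Averaging these vertices proves the claim with $\gamma = 1/(b'C)$.
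\end{proof}

\section{Expansions along the diagonal} \label{sec diag}

Let $\mathcal O$ be the localization of $\fK \otimes \fK$ at the kernel of the multiplication map. It is a regular local ring of dimension $n$. A separating transcendence basis $x_1, \dots, x_n$ of $\fK/k$ yields the parameters $t_i = 1 \otimes x_i - x_i \otimes 1$, and also Hasse derivatives $\partial^{[\mu]}$ on $\fK$, for $\mu \in \N^n$. The operator $\partial^{[\mu]} \otimes 1$ preserves $\fK \otimes W$ for any $k$-subspace $W \subset \fK$. It is linear over the second factor, and it sends $t^\nu$ to $\pm \binom\nu\mu t^{\nu - \mu}$.

Now let $\fL$ be a base field, and choose the basis so that $x_{d+1}, \dots, x_n$ is a separating basis of $\fL/k$. Write $\nu = (\nu', \nu'') \in \N^d \times \N^{n-d}$. We order $\N^n$ by comparing first $|\nu''|$, then $\nu''$ lexicographically, and then $\nu'$ lexicographically. Each $0 \ne s \in \mathcal O$ has a smallest term $g t^\nu$ with $g \in \fK^\times$. We call it the \emph{initial term}, and $\nu$ the \emph{exponent} of $s$. These do not depend on which factor is used as the coefficient field. Put
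\[ \Gamma(D) = \{ \text{exponents of nonzero elements of } \fK \otimes H^0(X, D) \}. \]
This set has $h^0(X, D)$ elements and depends only on the linear equivalence class of $D$. Also $\Gamma(D) + \Gamma(D') \subset \Gamma(D + D')$. We write $\be_i$ for the unit vectors and $\one$ for their sum.

\begin{lem} \label{exponents}
Let $D$ be a divisor on $X$, and $W = H^0(X, D)$.
\begin{enumerate}
\item The set $\Gamma(D)$ is stable under replacing any coordinates by zero.
\item The number of $\nu \in \Gamma(D)$ with $\nu'' = 0$ is $\dim_\fL \fL W$.
\item If $(0, \nu'') \in \Gamma(D)$, then it is the exponent of an element of $\fL \otimes W$.
\end{enumerate}
\end{lem}

\begin{proof}
For~(i), apply $\partial^{[\mu]} \otimes 1$, where $\mu$ consists of the coordinates to be removed. Then $\binom\nu\mu = 1$.

The ring $\mathcal O/(t_{d+1}, \dots, t_n)$ is a localization of the domain $\fK \otimes_\fL \fK$. This gives~(ii). For~(iii), note that an element of $\fL \otimes W$ is a power series in $t_{d+1}, \dots, t_n$ over the second factor. Choose an $\fL$-basis of $\fL \otimes W$ in which vectors with the same exponent have $\fL$-linearly independent initial coefficients. These coefficients stay independent over $\fK \otimes 1$ in $\fK \otimes_\fL \fK$. So the $\nu''$-part of the exponent of any $\fK$-linear combination is already that of a basis vector.
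\end{proof}

\begin{lem}[Adjoint sections] \label{adjoint}
Let $D$ and $S$ be divisors and $\lambda \in \Q_{>0}$, with $D - \lambda S$ big. If $\nu \in \N^n$ and $\nu + \one \in \lambda \, \Gamma(S)$, then $\nu \in \Gamma(K_X + D)$.
\end{lem}

\begin{proof}
Write $\nu + \one = \lambda \mu$, where $\mu$ is the exponent of $s \in \fK \otimes H^0(X, S)$. For $a = \lfloor \lambda (q-1) \rfloor$, the vector $q\nu + (q-1)\one - a\mu$ is non-negative and bounded independently of $q$. The corresponding monomial in the $t_i$ lies in $\fK \otimes H^0(X, E)$ for a fixed divisor $E$. For $q \gg 0$, the divisor $K_X + qD - aS - E$ has a nonzero section, and this is a unit of $\mathcal O$. Multiplying both by $s^a$, we see that $q\nu + (q-1)\one \in \Gamma(K_X + qD)$.

Take $\omega = \mathrm dx_1 \wedge \dots \wedge \mathrm dx_n$ and apply the map $c \otimes w \mapsto c^{1/q} \otimes \Tr_q(w)$. This is the Cartier operator of $X$ over the perfect closure of $\fK$. It sends $t^{q\xi + (q-1)\one}$ to $t^\xi$ and kills all other monomials. So we obtain a section of $K_X + D$ over that field with exponent $\nu$. Extending the field of coefficients does not change the set of exponents.
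\end{proof}

The next notion replaces the condition that a divisor is very positive in the direction of the base.

\begin{dfn}[Transversal elements]
An element $\theta \in \fL \otimes W$ is \emph{transversal of order $R \ge 1$, with coefficient $g$}, if its initial term is $g \, (t_{d+1} \cdots t_n)^R$.
\end{dfn}

\begin{lem} \label{transversal}
In this situation $g \in \fL W$, and there is a finite-dimensional $k$-subspace $W_0 \subset \fK$ such that
\[ g^a \fL \subset \fL^{(q)} W^a W_0 \qquad \text{for all $q$ and all integers $a \ge q/R$.} \]
\end{lem}

\begin{proof}
Differentiating the first factor and multiplying the factors shows $g \in \fL W$. Put $a_0 = \lfloor (q-1)/R \rfloor$ and $t = t_{d+1} \cdots t_n$. Let $W_0$ be spanned by the monomials in $x_{d+1}, \dots, x_n$ with all exponents at most $R$. The element $\theta^{a_0} t^{q-1-a_0R}$ of $\fL \otimes W^{a_0} W_0$ has initial term $g^{a_0} t^{q-1}$. Its image in
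\[ \fL \otimes_{\fL^{(q)}} \fK = \fK[t_{d+1}, \dots, t_n]/(t_{d+1}^q, \dots, t_n^q) \]
therefore equals $g^{a_0} t^{q-1} = \sum_\mu x^{(q-1)\one - \mu} \otimes g^{a_0} x^\mu$. Here $x^\mu$ runs through the monomials in $x_{d+1}, \dots, x_n$ with all exponents below $q$, which form a basis of $\fL$ over $\fL^{(q)}$. Comparing coefficients gives $g^{a_0} \fL \subset \fL^{(q)} W^{a_0} W_0$. Finally, $g^a \fL \subset g^{a_0} \fL W^{a - a_0}$.
\end{proof}

\section{Lifting sections from a fibre} \label{sec lift}

This section contains the positivity theorem for direct images that we need. The method is that of Keeler and Schwede~\cite{Kee08, Sch14}, iterated as in Siu's work on plurigenera~\cite{Siu02}. For related semipositivity theorems, see~\cite{Pat14, Eji17}. Fix a base field $\fL$ with $d \ge 1$, and a model $Y$.

\begin{dfn}
A divisor $D$ on $X$ \emph{carries} a Cartier divisor $B$ on $Y$ if there are $f \in \fK^\times$ and a divisor $E$ on $Y$ such that
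\[ f^j H^0(Y, jB - E) \subset \fL \, H^0(X, jD) \qquad \text{for all $j \gg 0$.} \]
\end{dfn}

This depends only on the linear equivalence classes of $D$ and $B$. It is preserved by taking multiples, and by subtracting an effective divisor from $B$. Moreover, $D$ carries $B$ whenever $\sO_Y(B)$ is generated by a subspace $V \subset \fL H^0(X, D)$ that defines a birational morphism. Indeed, the section ring of $B$ is then finite and birational over $\bigoplus V^j$, so there is a nonzero conductor. In particular, in the notation of Section~\ref{sec notation}, $N$ carries $H_Y$.

For the rest of this section, fix a divisor $S$ on $X$ and a transversal element of $\fL \otimes H^0(X, S)$ of order $R$, with coefficient $g$. Let $\lambda > 1/R$ be a rational number such that $\lambda S$ is integral, and put
\[ Q = \lceil - \lambda \ddiv_Y g \rceil, \qquad \Delta = \{ \lambda \ddiv_Y g \} \sim_\Q Q. \]

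\begin{lem}[One adjoint step] \label{step}
Let $A$ be ample and basepoint-free on $Y$. Assume that $D$ carries $B$ and that $B - (d+1)A$ is ample. Then $\fL H^0(X, K_X + \lambda S + D)$ contains a space of sections of $K_Y + Q + B$ which generates this sheaf on the snc locus of $(Y, \Delta)$. If $(Y, \Delta)$ is snc and $A$ is very ample, then $K_X + \lambda S + D$ carries $K_Y + Q + B$.
\end{lem}

\begin{proof}
We may assume $f = 1$ in the definition. Let $W_0 \subset H^0(X, E_0)$ be as in Lemma~\ref{transversal}. For $a \ge q/R$ and $j \gg 0$, we have
\begin{equation} \label{span}
g^a H^0(Y, jB - E) \subset \fL^{(q)} H^0(X, aS + jD + E_0).
\end{equation}
For $a = j = q$, the dimension of the left-hand side over $\fL^{(q)}$ grows like $q^n$. Hence $S + D$ is big. Choose $j_0$ such that $K_X + j_0(S + D) + \{ \lambda q \} S - E_0$ has a nonzero section for each of the finitely many values of $\{ \lambda q \}$. Multiply~\eqref{span} by that section, with $a = \lfloor \lambda q \rfloor - j_0$ and $j = q - j_0$. We find a divisor $E'$, independent of $q \gg 0$, such that
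\[ H^0(Y, \sM_q) \subset \fL^{(q)} H^0 \big( X, K_X + q(\lambda S + D) \big), \]
where $\sM_q = \sO_Y(K_Y + qB - a \ddiv_Y g - E')$. Consequently,
\[ \Tr_q H^0(Y, \sM_q) \subset \fL H^0(X, K_X + \lambda S + D). \]

After enlarging $E'$, we can write $\sM_q = \sO_Y(K_Y + q(Q + B) - G_q)$ with $0 \le G_q \le q\Delta + E''$ and $E''$ fixed. An snc pair with coefficients less than one is strongly $F$-regular~\cite{HW02}. So for $q \gg 0$, the map
\[ \Tr_q \colon \mathrm{Fr}^e_* \sM_q \longrightarrow \sO_Y(K_Y + Q + B) \]
is surjective on the snc locus. On the other hand, $\sM_q \cong \sO_Y(K_Y - E' + qB)$. By Serre vanishing, $(\mathrm{Fr}^e_* \sM_q)(-A)$ is $0$-regular with respect to $A$ for $q \gg 0$, hence globally generated. The space
\[ V = H^0(Y, A) \cdot \Tr_q H^0(Y, \sM_q(-qA)) \subset \Tr_q H^0(Y, \sM_q) \]
thus has the required property. Under the additional hypotheses, $V$ defines an embedding of $Y$.
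\end{proof}

\begin{prp}[Positivity] \label{positivity}
Assume that $(Y, \Delta)$ is snc and that $N$ carries a nef and big divisor $H_Y$. Let $\delta \in \Q_{>0}$, and let $A_1$ be an ample $\Q$-divisor such that $K_Y + Q + \delta H_Y - A_1$ is big. Then $a(K_X + \lambda S + \delta N)$ carries $aA_1$ for some integer $a > 0$. In particular, $K_X + \lambda S + \delta N$ is $\Q$-effective.
\end{prp}

\begin{proof}
Choose an ample $\Q$-divisor $A_0 \le \delta H_Y$ such that $K_Y + Q + A_0 - A_1$ is still big. Choose $r > 0$ such that $r\delta$, $rA_0$ and $rA_1$ are integral and $r(K_Y + Q + A_0 - A_1)$ has a nonzero section. Fix a very ample $A$. For $l \gg 0$, all the divisors
\[ (l - s) r A_0 + s r A_1 + i (K_Y + Q) - (d+1) A, \qquad 0 \le s \le l, \quad 0 \le i \le r, \]
are ample. We claim that $lr\delta N + sr(K_X + \lambda S)$ carries $(l-s)rA_0 + srA_1$ for $0 \le s \le l$. This is clear for $s = 0$. To pass from $s$ to $s + 1$, apply Lemma~\ref{step} $r$ times and then subtract an effective member of $|r(K_Y + Q + A_0 - A_1)|$. The case $s = l$ is the assertion.
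\end{proof}

\section{Foliations of positive slope} \label{sec foliation}

\begin{thm}[Approximate semipositivity] \label{approx}
Given $n$ and $\eps > 0$, the following holds for all sufficiently large $p$. Assume that $X$ is not separably uniruled. Let $N$ be a divisor such that $|N|$ is birational and $N - K_X$ is big. Then
\[ \mumax_\alpha(\sT_X) \le \eps \, N \cdot \alpha \qquad \text{for every movable class $\alpha$.} \]
\end{thm}

\subsection*{Step 0: Setup}

We may assume that $N$ is effective and that $N \cdot \alpha = 1$, so $K_X \cdot \alpha \le 1$. Put $H = H^0(X, N) \ni 1$. Let $\sF \subset \sT_X$ be the maximal destabilizing subsheaf, of rank $r$ and slope $\mu$, and suppose that $\mu > \eps$. Constants $C_i$ and the meaning of ``$p$ large'' depend only on $n$ and $\eps$.

By Lemma~\ref{instab} and~\eqref{nu}, we have $\bmu(\sF^\vee) \le -\frac34 \mu$ for $p$ large. By Lemma~\ref{tensor}, all quotients of $\sF \otimes \sF$ then have slope at least $\frac32 \mu$. So there is no nonzero map $\sF \otimes \sF \to \sT_X/\sF$, and $\sF$ is closed under the Lie bracket.

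We will use the following count twice. Let $\Phi^0 \supset \Phi^1 \supset \cdots$ be a filtration of the trivial sheaf $\Phi^0 = \sO_X \otimes H^j$ by saturated subsheaves, with intersection $\Phi^\infty$. Assume that its nonzero graded pieces satisfy
\begin{equation} \label{graded}
\rk \gr^l \le \binom{l + r - 1}{r - 1} \qquad \text{and} \qquad \mu_\alpha(\gr^l) \le j - l\mu/2.
\end{equation}
The sheaf $\sQ = \Phi^0/\Phi^\infty$ is globally generated, so its degree is non-negative. Hence the average of $l$, weighted by $\rk \gr^l$, is at most $2j/\eps$. At least half of the rank of $\sQ$ therefore comes from $l \le 4j/\eps$. We conclude that
\begin{equation} \label{count}
\rk \sQ \le C_1 j^r \qquad \text{and} \qquad c_1(\sQ) \cdot \alpha \le C_1 j^{r+1}.
\end{equation}

\subsection*{Step 1: First integrals of bounded degree}

Let $\Phi^l$ consist of those $\sum c_i \otimes w_i$ for which
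\[ \textstyle\sum c_i \, \partial_1 \cdots \partial_a (w_i) = 0 \]
for all $0 \le a < l$ and all rational sections $\partial_1, \dots, \partial_a$ of $\sF$. On $\Phi^l$, the same expression with $a = l$ is $\fK$-multilinear in the $\partial_i$. It is symmetric because $\sF$ is closed under brackets. By the Leibniz rule, it may be computed in a local trivialization of $\sO_X(jN)$. Thus $\gr^l$ embeds into the symmetric tensors in $(\sF^\vee)^{\otimes l}(jN)$, and~\eqref{graded} follows from Lemma~\ref{tensor}.

Fix $j = j(n, \eps)$ with $\binom{j + r + 1}{r + 1} > C_1 j^r$, and assume $p > j$. The generic fibre of $\Phi^\infty$ is a subspace of $\fK \otimes H^j$, stable under $\partial \otimes 1$ for all rational sections $\partial$ of $\sF$. So the entries of its reduced echelon basis are killed by $\sF$. Up to sign, they are ratios of Pl\"ucker coordinates with a common denominator. Hence they lie in $H^0(X, D_1)$ for one effective divisor $D_1 \sim c_1(\sQ)$, and $D_1 \cdot \alpha \le C_2$ by~\eqref{count}.

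Let $\fL'$ be the field generated over $k$ by these entries. Since $\Phi^\infty \subset \Phi^1$ consists of linear relations, $\dim_{\fL'} \fL' H^j \le C_1 j^r$. If $\dim \Omega^1_{\fK/\fL'} > r$, then $r + 1$ elements of $H$ would be $p$-independent over $\fL'$. Their monomials of degree at most $j$ would be linearly independent, contrary to the choice of $j$. So, putting $c = n - r$, there are entries $z_1, \dots, z_c$ whose differentials form a basis of the annihilator of $\sF$ at the generic point.

Let $\fL$ be the algebraic closure of $k(z_1, \dots, z_c)$ in $\fK$. It is a base field with $d = r$, and $\sF$ is the sheaf of $\fL$-derivations. In particular, $\sF$ is $p$-closed. Let $D_z \le D_1$ be the smallest effective divisor with all $z_i \in H^0(X, D_z)$. The form $\mathrm dz_1 \wedge \dots \wedge \mathrm dz_c$ defines an effective divisor
\[ \Xi \sim K_X + c_1(\sF) + (c + 1) D_z, \qquad \Xi \cdot \alpha \le C_3 + n\mu. \]

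\subsection*{Step 2: The leaves have bounded degree}

Now let $j$ be arbitrary. This time, filter $\fK \otimes H^j$ by the order of vanishing along the diagonal in $\fK \otimes_\fL \fK$. Then $\rk \sQ = \dim_\fL \fL H^j$. We claim that taking leading forms gives an embedding
\begin{equation} \label{poles}
\gr^l \hookrightarrow \Sym^l(\sF^\vee) \big( jN + 2 \lfloor l/p \rfloor \Xi \big).
\end{equation}
To check this, let $A$ be the local ring of a prime divisor of $X$. After a change of affine chart on $\PP^c$, we may assume $z_i \in A$. As $\sF$ is a $p$-closed foliation and a subbundle over $A$, there are \'etale coordinates $x_1, \dots, x_r, y_1, \dots, y_c$ on $A$ such that $\sF$ is spanned by the $\partial/\partial x_i$~\cite{Eke87}. Then $J = \det(\partial z/\partial y)$ is a local equation of $\Xi$.

Write $\delta w = 1 \otimes w - w \otimes 1$. Since $\sF$ kills the $z_i$, the Taylor series $\delta z_i$ lie in $A[[(\delta x)^p, \delta y]]$. The completion of $\fK \otimes_\fL \fK$ is obtained by solving $\delta z = 0$ for $\delta y$. By Lemma~\ref{hensel}, the solution lies in $A[[(\delta x)^p/J^2]]$. So for $w \in A$, the terms of degree $l$ in the expansion of $1 \otimes w$ have coefficients in $J^{-2\lfloor l/p \rfloor} A$. This proves~\eqref{poles}.

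By Lemma~\ref{tensor}, we get $\mu_\alpha(\gr^l) \le j - \frac34 l \mu + \frac{2l}p (C_3 + n\mu)$, so~\eqref{graded} holds for $p$ large. Thus $\dim_\fL \fL H^j \le C_1 j^r$ for all $j$, and the fibre $F$ has degree at most $r! \, C_1$. By Lemma~\ref{resolution}, for $p$ large it has a smooth model $Y$, and $K_Y$ is pseudo-effective.

\subsection*{Step 3: Frobenius base change}

Let $\pi \colon X_1 \to X$ be the normalization of $X$ in $\fK_1 = \fK \otimes_\fL \fL^{1/p}$. As $\pi$ is purely inseparable, $X_1$ is $\Q$-factorial. It has the base field $\fL^{1/p}$, with the smooth model $Y_1 = Y \otimes_\fL \fL^{1/p}$. In the notation of Step~2, the $x_i$ and the $y_i^{1/p}$ are \'etale coordinates on $X_1$. This gives the usual formula
\[ K_{X_1} \sim_\Q \pi^* \Big( {-c_1(\sF)} + \tfrac1p \big( K_X + c_1(\sF) \big) \Big). \]
The divisor $S = \frac cp \pi^* D_z$ is integral, since $\frac1p \pi^* D_z$ is the common pole divisor of the $z_i^{1/p}$. The element $\prod_i \delta(z_i^{1/p})$ of $\fL^{1/p} \otimes H^0(X_1, S)$ is transversal of order one, with coefficient $1$. Apply Proposition~\ref{positivity} to $X_1$, $Y_1$ and $\pi^* N$, with $\lambda = 2$, $Q = 0$ and arbitrarily small $\delta$. It shows that $K_{X_1} + 2S$ is pseudo-effective. Hence
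\[ 0 \le -r\mu + \tfrac1p (1 + r\mu + 2nC_2). \]
Since $\mu > \eps$, this is absurd for $p$ large. \qed

\section{Successive minima} \label{sec minima}

In this section we find a fibration with bounded fibres, transversally to which $N$ is very positive. Over the complex numbers, results of this type are proved in~\cite{HK03, AI20}. They rely on the differentiation lemma of~\cite{EKL95}, whose proof needs separability. We get around this by differentiating in both variables. This has a bounded cost because $N - K_X$ is big.

\begin{thm}[A fibration with bounded fibres] \label{fibration}
Given $n$ and a function $R \colon \N \to \N_{>0}$, there is a number $b_0$ such that the following holds for $p > b_0$. Let $N$ be a divisor on $X$ such that $|N|$ is birational and $N - K_X$ is big, and put $H = H^0(X, N)$. Then there are an integer $b \le b_0$ and a base field $\fL$, possibly equal to $k$ or $\fK$, such that:
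\begin{enumerate}
\item The fibre $F$ has degree at most $b$.
\item Suppose $d \ge 1$. Let $D$ be a divisor on $X$ and $\lambda \in \Q_{>0}$, with $\lambda N - D$ big. Let $B$ be a divisor on a model $Y$ dominating $F$. If $\sO_Y(B)$ is generated in codimension one by a subspace $V \subset \fL H^0(X, D)$, then $B \cdot H_Y^{d-1} \le b\lambda$.
\item $\fL \otimes H^0(X, (n+2)N)$ contains a transversal element of order $R(b)$.
\end{enumerate}
\end{thm}

\subsection*{Step 0: Setup}

We may assume that $N$ is effective. Put $W_j = H^0(X, jN)$. For $\tau > 0$, let $I_\tau \subset \mathcal O$ be the ideal generated by all $s \in \fK \otimes W_j$ with $\ord s > \tau j$, for all $j \ge 1$. It is the maximal ideal for $\tau < 1$, and zero for $\tau \gg 0$. So the numbers
\[ \sigma_i = \sup \{ \tau : \dim \mathcal O/I_\tau < i \} \]
satisfy $1 \le \sigma_1 \le \dots \le \sigma_n < \sigma_{n+1} = \infty$.

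For an integer $\tau \ge 1$, put
\[ \kappa = 8(n+1)\tau, \qquad b_1 = n! \, (2\kappa\tau)^n, \qquad b = 2^n b_1, \qquad \tau^+ = b^2 (R(b) + 2). \]
Define $\tau_0 = 1$ and $\tau_{i+1} = \tau_i^+$, and let $b_0$ be the value of $b$ for $\tau_n$. Let $d \ge 0$ be minimal with $\sigma_{d+1} \ge \tau_{d+1}$, and from now on let $\tau = \tau_d$. Then $\sigma_i < \tau$ for $i \le d$, and $\sigma_{d+1} \ge \tau^+ > 2\kappa\tau$. Hence both $I_\tau$ and $I_{\kappa\tau}$ have dimension $d$. Choose a prime $\frp \supset I_\tau$ with $\dim \mathcal O/\frp = d$.

We regard $\mathcal O$ as the local ring of $X_\fK$ at the diagonal point, the first factor being the field of scalars. Let $Z \subset X_\fK$ be the $d$-dimensional subvariety defined by $\frp$.

\subsection*{Step 1: An upper bound for the volume}

Take any $\sigma_i' > \sigma_i$. The tangent cone of $\mathcal O/I_{\sigma_i'}$ has dimension at least $i$. So over $\overline\fK$, the tangent space has a basis $\xi_1, \dots, \xi_n$ with $\xi_i$ in the $i$-th cone. Let $\phi$ be the leading form of some $s \in \fK \otimes W_j$. A nonzero Hasse derivative of $\phi$ is, up to sign, the leading form of $(\partial^{[\mu]} \otimes 1) s \in \fK \otimes W_j$. So it vanishes at $\xi_i$ if its degree exceeds $\sigma_i' j$. In the coordinates dual to the $\xi_i$, this means that $\phi$ has degree at most $\sigma_i' j$ in the $i$-th variable. Therefore $\dim W_j \le \prod (\sigma_i' j + 1)$, and
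\begin{equation} \label{box}
\vol(N) \le n! \, \sigma_1 \cdots \sigma_n.
\end{equation}

\subsection*{Step 2: Differentiation}

We claim that for $s \in \fK \otimes W_j$,
\begin{equation} \label{diff}
\ord s \ge 2\tau j \quad \Longrightarrow \quad \ord_\frp s \ge (\ord s)/\kappa.
\end{equation}
Choose a separating basis $x_1, \dots, x_n \in H$, and put $\Xi = \ddiv(\mathrm dx_1 \wedge \dots \wedge \mathrm dx_n) + 2nN$. Let $A$ be the local ring of a prime divisor, with \'etale coordinates $y_i$, and let $f$ be a local equation of $N$. In Taylor series, substitute $1 \otimes y_i - y_i \otimes 1 = f u_i$. Then $1 \otimes W_j \subset f^{-j} A[[u]]$. The series $f t_i \in A[[u]]$ have Jacobian $J = f^{2n} \det(\partial x/\partial y)$, which is a local equation of $\Xi$. In particular $\Xi \ge 0$. By Lemma~\ref{hensel}, we have $u_i \in A[[t/J^2]]$. This shows that
\[ \partial^{[\nu]} W_j \subset H^0(X, jN + 2|\nu|\Xi). \]

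Let $s'$ be a Hasse derivative of $s$ with respect to both factors, of total order $l < (\ord s)/\kappa$. Then $s' \in \fK \otimes H^0(X, jN + 2l\Xi)$, and
\[ \ord s' \ge \ord s - l > \tau \big( j + (4n + 3) l \big). \]
As $(4n+3)N - 2\Xi$ is big, some power $(s')^a$ times a unit lies in $\fK \otimes W_{a(j + (4n+3)l)}$, and hence in $I_\tau$. So $s' \in \frp$. Since $\mathcal O$ is essentially smooth over the perfect field $k$, the order along $\frp$ is detected by these derivatives. This proves~\eqref{diff}.

\subsection*{Step 3: B\'ezout's theorem}

The ideal $I_{\sigma_i/2}$ has height at least $n - i + 1$. For $j$ sufficiently divisible, prime avoidance therefore gives $s_n, \dots, s_{d+1} \in \fK \otimes W_j$, with $\ord s_i > \sigma_i j/2$, that generate an ideal of height $n - d$. They lie in $\frp$, so they are a system of parameters of $\mathcal O_\frp$. By~\eqref{diff}, their intersection multiplicity along $Z$ is at least $\prod_{i > d} (\sigma_i j/2\kappa)$.

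Let $\deg_j Z$ be the degree over $\fK$ of the image of $Z$ under $|jN|$. This map is birational on $Z$, because $Z$ dominates $X$. The moving part of $|jN|$ has top self-intersection at most $j^n \vol(N)$. By the refined B\'ezout theorem~\cite[Ch.~12]{Ful98},
\[ \deg_j Z \cdot \prod_{i > d} \frac{\sigma_i j}{2\kappa} \le j^n \vol(N). \]
Together with~\eqref{box} and $\deg_j Z \ge j^d \deg_1 Z \ge j^d$, this yields
\begin{equation} \label{bezout}
\deg_j Z \le b_1 j^d \qquad \text{and} \qquad \sigma_{d+1} \cdots \sigma_n \le (2\kappa)^n \vol(N).
\end{equation}
In particular $\deg_1 Z \le b_1 < p$. The geometric multiplicity of $Z$ is a power of $p$ that divides $\deg_1 Z$. So $Z$ is geometrically reduced.

\subsection*{Step 4: The base field}

Let $\mathsf U$ be an algebraic closure of the residue field of $\frp$. The two factors give embeddings $x, y \colon \fK \to \mathsf U$, which we also view as points of $X(\mathsf U)$. Let $Z_x, Z_y \subset X_{\mathsf U}$ be the corresponding base changes of $Z$. Both contain $y$. The scheme $Z_x$ is smooth at $y$, since $y$ lies over the generic point of $Z$.

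Let $s \in \fK \otimes W_j$ have order greater than $\kappa\tau j$. By~\eqref{diff}, its base change $s_x$ vanishes at $y$ to order greater than $\tau j$. The space of sections with this property is the base change along $y$ of a subspace of $I_\tau$. So $s_x$ vanishes on $Z_y$. Since $\frp$ is a minimal prime of $I_{\kappa\tau}$, such sections $s_x$ cut out the set $Z_x$ near $y$. Hence $Z_y = Z_x$ near $y$. In particular, only one geometric component of $Z$ passes through the diagonal point. As this point is $\fK$-rational, $Z$ is geometrically integral, and $Z_x = Z_y$.

Let $\fL \subset \fK$ be the residue field of the point defined by $Z$ in the Hilbert scheme of $X$. Then $Z$ descends to a geometrically integral variety $Z_0 \subset X_\fL$, and $x = y$ on $\fL$. The latter says that the generic point of $Z_0$ is the kernel of the multiplication map $\fL \otimes \fK \to \fK$. So $Z_0$ has function field $\fK$, and $\fL$ is a base field with $\operatorname{trdeg}(\fK/\fL) = d$.

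Now~(i) follows from~\eqref{bezout}. In the situation of~(ii), for sufficiently divisible $a$ there is $f \in \fK^\times$ with $f V^a H^{\lambda a} \subset \fL W_{2\lambda a}$. Let $B'$ be the moving part of $V$ on a model $Y' \to Y$ where it is free. By~\eqref{bezout}, $(B' + \lambda H_{Y'})^d \le b_1 (2\lambda)^d$. Hence $B \cdot H_Y^{d-1} = B' \cdot H_{Y'}^{d-1} \le b\lambda$.

\subsection*{Step 5: The transversal element}

If $d = n$, any nonzero section will do. So let $d < n$. Choose new coordinates adapted to $\fL$ as in Section~\ref{sec diag}, with $x_1, \dots, x_d \in H$. For $i > d$, put
\[ w_i = \sup \{ a/j : a\be_i \in \Gamma(jN) \}. \]
For sufficiently divisible $j$, we have $\dim_\fL \fL W_j \le \deg_j Z + d \le b_1 j^d + d$. By Lemma~\ref{exponents}, $\dim W_j \le (b_1 j^d + d) \prod_{i > d} (w_i j + 1)$. Combined with~\eqref{bezout}, this gives
\[ \sigma_{d+1} \cdots \sigma_n \le b^2 \, w_{d+1} \cdots w_n. \]

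Suppose that $n - i + 1$ of the numbers $w_l$ exceed some $\tau'$. Then $I_{\tau'}$ contains $n - i + 1$ elements whose initial monomials are powers of distinct variables $t_l$ with $l > d$. Modulo the other variables, they generate an ideal of finite colength. Hence $I_{\tau'}$ has height at least $n - i + 1$, and $\tau' \le \sigma_i$. In other words, the $w_l$ in increasing order are bounded by $\sigma_{d+1}, \dots, \sigma_n$, respectively. It follows that every $w_l$ is at least $\sigma_{d+1}/b^2 \ge R(b) + 2$.

For sufficiently divisible $j$, the set $\Gamma(jN)$ therefore contains $j(R(b) + 1)\be_i$ for $i > d$. It also contains $j\be_i$ for $i \le d$. Putting $\nu = R(b) \sum_{i > d} \be_i$, we get $j(\nu + \one) \in \Gamma(njN)$. Lemma~\ref{adjoint}, applied to $D = (n+2)N - K_X$, gives $\nu \in \Gamma((n+2)N)$. Now~(iii) follows from Lemma~\ref{exponents}(iii). \qed

\section{Proof of Theorem~\ref{birat}} \label{sec birat}

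Let $m \ge 1$ be minimal such that $|mM|$ is birational, and put $N = mM$ and $H = H^0(X, N)$. For each $b$, let $\gamma_b = \gamma(n, 4b(3n + 9) + 1)$ be the constant from Lemma~\ref{gamma}. Fix a function $R$ with
\[ R(b) \ge 4(n+1)(n+2) \qquad \text{and} \qquad R(b) \ge 2(n+3) b/\gamma_b. \]
Theorem~\ref{fibration} provides $b \le b_0$, a base field $\fL$ and a transversal element $\theta$ of order $R = R(b)$, with coefficient $g$. Here $b_0$ depends only on $n$. We take $p$ so large that this theorem applies, and that Lemma~\ref{resolution} applies to all degrees up to $4b_0(3n+9) + 1$. It suffices to bound $m$ in terms of $n$ and $b$.

\subsection{The case $d = 0$}

By Lemma~\ref{exponents}, the set $\Gamma((n+2)N)$ contains $R\one$, $0$ and all $R\be_i$. Put $m_1 = \lceil 2(n+2)m/R \rceil + 2$. Apply Lemma~\ref{adjoint} with $S = 2(n+2)N$, $\lambda = 1/R$ and $D = m_1 M - K_X$. It shows that $\Gamma(m_1 M)$ contains $0$ and all $\be_i$. So there is an effective divisor $M_1 \sim m_1 M$ such that $H^0(X, M_1)$ contains a separating basis $x_1, \dots, x_n$.

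Put $D = nM_1 + 2M - K_X$. For $q \gg 0$, the sections of $K_X + q(2M - K_X)$ span $\fK$ over $k(x)$, by bigness. Multiplying by monomials in the $x_i$, we see that the sections of $K_X + qD$ span $\fK$ over $k(x)^{(q)}$. Applying $\Tr_q$, those of $K_X + D$ span $\fK$ over $k(x)$. Hence $|K_X + D + M_1|$ is birational. By minimality,
\[ m \le (n+1) m_1 + 2 \le m/2 + 3n + 5, \]
so $m \le 6n + 10$.

\subsection{Bounding the fractional part}

From now on, $d \ge 1$. Put $m' = (n+3)m$ and $S = m'M$. Any $0 \ne u \in \fL H$ lifts to $\fL \otimes H$. Multiplying $\theta$ by a lift gives a transversal element of $\fL \otimes H^0(X, S)$ of order $R$, with coefficient $gu$.

Fix $0 \ne u_0 \in H$. Let $Y_0$ be the normalization of $F$, and measure degrees on $Y_0$ by $A = H_{Y_0}$. Let $\Sigma_0$ be the support of the fractional part of $\frac1{m'} \ddiv_{Y_0}(gu_0)$. We claim that
\[ \deg \Sigma_0 \le 4b(3n + 9). \]
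For an integer $m' \le l < 2m'$, apply Lemma~\ref{step} on $Y_0$ with $\lambda = l/m'$, $D = (d+2)N$ and $B = (d+2)A$. The snc locus contains all points of codimension one. Also $(3n+9)N - (K_X + lM + D)$ is big. So Theorem~\ref{fibration}(ii) gives
\[ 0 \le \deg(K_{Y_0} + B) + \deg \big\{ \tfrac l{m'} \ddiv_{Y_0}(gu_0) \big\} \le b(3n + 9). \]
The case $l = m'$ shows that the first summand is non-negative. As $l$ varies, the coefficient of any component of $\Sigma_0$ in the second summand has mean value at least $1/4$. Averaging over $l$ proves the claim.

\subsection{End of proof}

The image of $\Sigma_0$ in $F$ lies on a hypersurface of degree at most $4b(3n+9)$ that does not contain $F$. Let $\Sigma$ be its union with the hyperplane $u_0 = 0$, and take $Y$, $G$ and $G_0$ as in Lemma~\ref{resolution}. Then $K_Y$ is pseudo-effective. Let $u \in \fL H$ define $G_0$. The divisor
\[ \tfrac1{m'} \ddiv_Y(gu) = \tfrac1{m'} \ddiv_Y(gu_0) + \tfrac1{m'} \ddiv_Y(u/u_0) \]
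is integral away from $G + G_0$. Along $G_0$, its coefficients are congruent to $1/m'$ modulo~$\Z$.

Now put $l = \lfloor m'/R \rfloor + 1$ and $\lambda = l/m'$, so that $1/R < \lambda < 1$. Form $Q$ and $\Delta$ as in Section~\ref{sec lift}, for the coefficient $gu$. Then $G_0 \subset \operatorname{supp} \Delta \subset G + G_0$ and $\Delta \equiv Q$. By Lemma~\ref{gamma}, the divisor $K_Y + Q - \gamma_b H_Y$ is pseudo-effective.

Given $\delta \in \Q_{>0}$, let $A_1$ be the sum of $\gamma_b H_Y$ and a sufficiently small ample $\Q$-divisor. By Proposition~\ref{positivity}, a multiple of $K_X + lM + \delta N$ carries the same multiple of $A_1$. Apply Theorem~\ref{fibration}(ii) to the free divisors $jB - E$ in the definition of carrying, and let $j \to \infty$. As $M - K_X$ is big, we get
\[ \gamma_b \le A_1 \cdot H_Y^{d-1} \le b \Big( \frac{l + 1}m + \delta \Big) \le \frac{(n+3)b}R + \frac{2b}m + b\delta. \]
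Letting $\delta \to 0$, the choice of $R$ gives $m \le 4b/\gamma_b$. \qed

\section{Proof of Theorem~\ref{main}} \label{sec main}

Call a movable class $\alpha$ \emph{exposed} if the pseudo-effective cone has a boundary point $\beta$ at which $\{ \alpha = 0 \}$ is the only supporting hyperplane. By~\cite[Thm.~18.8]{Roc70}, a divisor class is pseudo-effective as soon as it is non-negative on all exposed classes.

\begin{lem}[Making divisors big] \label{exposed}
Let $\alpha$ be exposed, let $D_1, D_2$ be divisors with $D_i \cdot \alpha > 0$, and let $\delta > 0$. Then there is a divisor $E$ with $|E \cdot \alpha| < \delta$ such that $D_1 + E$ and $D_2 + E$ are big.
\end{lem}

\begin{proof}
A linear form that is non-negative on the open convex cone $\mathrm{Big}(X) + \R\beta$ vanishes at $\beta$, so it is a multiple of $\alpha$. Hence this cone is the half-space $\{ \alpha > 0 \}$. Choose $\lambda_0 \ge 0$ such that both $D_i + \lambda_0 \beta$ are big. By Dirichlet's approximation theorem, there are divisors $E$ and numbers $\lambda \ge \lambda_0$ with $E - \lambda\beta$ arbitrarily close to zero in $N^1(X)_\R$. Then $E \cdot \alpha$ is small, and
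\[ D_i + E = (D_i + \lambda_0 \beta) + (E - \lambda\beta) + (\lambda - \lambda_0)\beta \]
is big.
\end{proof}

By Lemma~\ref{tensor}, applied to $\sQ^\vee \subset \sT_X^{\otimes m}$, Theorem~\ref{main} follows from this more precise statement.

\begin{thm} \label{slope}
If $X$ is not separably uniruled and $p \ge p_0(n, \eta)$, then $K_X$ is pseudo-effective, and $\bmu_\alpha(\sT_X) \le \eta \, K_X \cdot \alpha$ for every movable class $\alpha$.
\end{thm}

\begin{proof}
We may assume $\eta \le 1/(n+1)$. Let $m_0$ be as in Theorem~\ref{birat}, and put $\eps = \eta/(4m_0)$. Take $p$ so large that Theorems~\ref{birat} and~\ref{approx} apply, and that $p \ge 8n/\eta$.

First let $\alpha$ be exposed. Let $\sF \subset \sT_X$ be the maximal destabilizing subsheaf, and suppose that its slope $\mu$ is positive. Put $\chi = \max\{0, K_X \cdot \alpha\}$. Let $D = c_1(\sF) + K_X$ if $\chi > 0$, and $D = c_1(\sF)$ otherwise. In both cases, $D$ and $D - K_X$ have positive degree. By Lemma~\ref{exposed}, there is a divisor $M = D + E$ such that $M$ and $M - K_X$ are big and
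\[ M \cdot \alpha \le (n+1)\mu + \chi. \]
By Theorem~\ref{birat}, we may apply Theorem~\ref{approx} to $N = mM$ for some $m \le m_0$. This gives
\[ \mu \le \tfrac\eta4 \big( (n+1)\mu + \chi \big) \le \tfrac14 \mu + \tfrac\eta4 \chi, \]
so $\mu \le \frac\eta2 \chi$. If $K_X \cdot \alpha$ were negative, we would have $\mu > 0$ and $\chi = 0$, a contradiction. Thus for all exposed $\alpha$,
\[ K_X \cdot \alpha \ge 0 \qquad \text{and} \qquad \mumax_\alpha(\sT_X) \le \tfrac\eta2 K_X \cdot \alpha. \]

It follows that $K_X$ is pseudo-effective, and so is $\frac\eta2 \rk(\sG) K_X - c_1(\sG)$ for every subsheaf $\sG \subset \sT_X$. Hence both inequalities hold for all movable $\alpha$. By~\eqref{nu}, we have $\nu \le 2 K_X \cdot \alpha$. Lemma~\ref{instab} now gives $\bmu_\alpha(\sT_X) \le (\frac\eta2 + \frac{4n}p) K_X \cdot \alpha \le \eta \, K_X \cdot \alpha$.
\end{proof}

\section{Proof of Theorem~\ref{main CY} and of the corollaries}

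We set $p_0(n) = p_0(n, 1)$.

\subsection{Proof of Corollary~\ref{cor c2}}

Apply Theorem~\ref{slope} with a small number $\eta'$. Put $h = K_X + \delta H$ for $\delta \in \Q_{>0}$, and $\alpha = h \cdot H^{n-2}$. We omit the factor $H^{n-2}$ from intersection numbers. For $e \gg 0$, the Harder--Narasimhan factors $\sG_i$ of $\mathrm{Fr}^{e*} \Omega^1_X$ are strongly semistable, and hence satisfy Bogomolov's inequality~\cite[Thms.~2.7 and~3.2]{Lan04}. Put $a_i = p^{-e} c_1(\sG_i) \cdot h$. Then $\sum a_i = K_X \cdot h$ and $a_i \ge -\eta' \rk(\sG_i) \, K_X \cdot h$. So $\sum |a_i| \le (1 + 2n\eta') K_X \cdot h$. By the Hodge index theorem, and since $K_X \cdot h \le h^2$,
\[ K_X^2 - 2c_2(X) \le \sum_i \frac{c_1(\sG_i)^2}{p^{2e} \rk \sG_i} \le \frac{\sum a_i^2}{h^2} \le (1 + 2n\eta')^2 \, K_X \cdot h. \]
Let $\delta \to 0$, and choose $\eta'$ such that $(1 + 2n\eta')^2 \le 1 + 2\eta$. \qed

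\subsection{Proof of Theorem~\ref{main CY}}

By Theorem~\ref{slope}, we have $\bmu_\alpha(\sT_X) \le 0 = \mu_\alpha(\sT_X)$ for all movable $\alpha$. This proves~(i), and it follows that $\bmu_\alpha(\Omega_X^1) = 0$ as well. By Lemma~\ref{tensor}, all subsheaves of $\sE$ have non-positive slope. This is~(ii), as $\Omega^{[i]}_X$ embeds into the $i$-th reflexive tensor power.

For~(iii), let $\sG \subset \sE$ be the saturated subsheaf generically spanned by the global sections. Choose sections that form a basis of $\sG$ at the generic point. Their wedge product has no divisorial zeros, because $\sG$ has non-positive degree. So they trivialize $\sG$ in codimension one, and every other section is a $k$-linear combination of them.

The inequality in~(iv) is the computation of the previous subsection with $K_X \equiv 0$ and $\eta' = 1$. Finally, invariant $1$-forms on the Albanese variety pull back injectively to $X$~\cite{Igu55}. By~(iii), the Albanese map has surjective differential at the generic point. \qed

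\subsection{Proof of Corollary~\ref{cor van}}

Suppose that $\sL \subset (\Omega^1_X)^{\otimes m}$ is big. If $X$ is separably uniruled, then a free rational curve passes through a general point. On such a curve $\sL$ has non-positive degree, which is absurd. Otherwise, use the inclusion $\Omega^1_X \subset \sT_X^{\otimes (n-1)}(K_X)$. Together with Theorem~\ref{slope} and Lemma~\ref{tensor}, it shows that $mnK_X - c_1(\sL)$ is pseudo-effective. So $K_X$ is big, contrary to our assumption.

In particular, $H^0(X, \Omega_X^i \otimes L^{-j}) = 0$ for all $i$ and all $j \ge 1$. By~\cite[Prop.~11.3]{Gra21}, this vanishing implies the Logarithmic Extension Theorem for the cone. Since $\mathrm{Fr}_* \sO_X/\sO_X \subset \mathrm{Fr}_* \Omega_X^1$, it also shows that the Frobenius maps $H^1(X, L^{-j}) \to H^1(X, L^{-pj})$ are injective. These groups vanish for $j \gg 0$, so $H^1(X, L^{-1}) = 0$. \qed

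\section{Sharpness of results} \label{sharp}

Both examples are inseparable cyclic covers in the sense of Koll\'ar~\cite{Kol95}, as presented in~\cite[Sec.~11]{Gra21}. Being purely inseparable over smooth varieties, they are $\Q$-factorial.

\begin{exm}[The error term is necessary]
Let $\pi \colon X \to \PP^2$ be the cover obtained by taking the $p$-th root of a general form of degree $pa$, where $a \ge 4$. Then $X$ is canonical, and $\omega_X = \pi^* \sO((p-1)a - 3)$ is ample. The sheaf $\Omega_X^1$ has the quotient $\Omega^1_{X/\PP^2} = \pi^* \sO(-a)$. So $\Omega_X^1$ is not generically semipositive up to $\eta K_X$ for any $\eta \le 1/(p-1)$.
\end{exm}

\begin{exm}[The bound must depend on the dimension]
Let $n \ge \max\{2, p - 2\}$. By~\cite[Prop.~11.1]{Gra21}, there is an $n$-dimensional cover $X$ of a smooth hypersurface with canonical singularities and $\omega_X \cong \sO_X$, such that $\Omega_X^{[n-1]}$ contains an ample line bundle. So Theorem~\ref{main CY} fails in dimension $n$ for every prime $p \le n + 2$.
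\end{exm}

\end{document}
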